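\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\db}[1]{[\![#1]\!]}

\begin{document}

\title[Optimal Sobolev regularity of multiple valued maps]{On the optimal Sobolev regularity of energy minimizing multiple valued maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the gradient of a Dirichlet energy minimizing $Q$-valued map lies locally in weak $L^{2Q/(Q-1)}$, in every dimension and codimension, with a bound by the energy alone. More generally, its derivatives of order $\ell$ lie in weak $L^{2Q/(\ell Q-1)}$. These exponents are optimal. As a consequence, the gradient $L^p$ estimate of De Lellis and Spadaro for area-minimizing currents holds for every exponent below $Q/(Q-1)$, and the threshold exponent in Almgren's Lipschitz approximation is $1/(3Q-1)$.
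\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multiple valued maps}
Let $\mathcal A_Q(\R^n)$ be the space of unordered $Q$-tuples $\sum_i\db{P_i}$ of points of $\R^n$, with its usual metric $\mathcal G$. We study maps $u=\sum_i\db{u_i}$ from a domain of $\R^m$ into $\mathcal A_Q(\R^n)$ which minimize
\[
\Dir(u,\Omega)=\int_\Omega|Du|^2=\int_\Omega\sum_i|Du_i|^2
\]
for their boundary values, and we call them \emph{minimizers}. Almgren \cite{Alm} introduced them as the linear model for area-minimizing currents of higher codimension. Our reference for their theory is \cite{DS1}.

Outside a closed set $\Sing u$ of dimension at most $m-2$, a minimizer is locally a sum of $Q$ harmonic functions. Hence $|D^\ell u|^2=\sum_i|D^\ell u_i|^2$ is defined almost everywhere. Derivatives may blow up along $\Sing u$. For $n\ge2$ the basic example is the minimizer
\begin{equation}\label{example}
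u(z,t)=\sum_{w^Q=z}\db{w},\qquad (z,t)\in\mathbf C\times\R^{m-2},
\end{equation}
for which $|D^\ell u|$ is a positive multiple of $|z|^{1/Q-\ell}$.

\subsection{Higher integrability}
The gradient of a minimizer is known to be better than square integrable.

\begin{theorem}[De Lellis--Spadaro \cite{DS2}, Spadaro \cite{Sp}]\label{known}
There is an exponent $p_0(m,n,Q)>2$ such that $|Du|\in L^{p_0}_{loc}$ for every minimizer $u$. If $m=2$, then $|Du|\in L^q_{loc}$ for every $q<2Q/(Q-1)$, and this range is optimal.
\end{theorem}

The exponent $p_0$ comes from a reverse H\"older inequality and Gehring's lemma. The planar statement relies on the structure theory of two-dimensional minimizers. To our knowledge, the optimal exponent for $m\ge3$ has remained open.

The question is of interest because Theorem \ref{known} is the first step of the regularity theory for currents in \cite{DS2}. Let $T$ be an $m$-dimensional integral current such that
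\begin{equation}\label{current}
\begin{gathered}
T\text{ is area-minimizing and has no boundary in }B_4\times\R^n,\\
\text{and its projection onto }\R^m\text{ is }Q\db{B_4}.
\end{gathered}
\end{equation}
Its excess measure, its excess and its maximal excess are
\[
\mathbf e(A)=\|T\|(A\times\R^n)-Q|A|,\qquad E=\frac{\mathbf e(B_4)}{|B_4|},\qquad
\mathbf m(x)=\sup_{0<s\le1}\frac{\mathbf e(B_s(x))}{|B_s|}.
\]
Let $\mathbf d$ be the density of $\mathbf e$. The gradient $L^p$ estimate of \cite{DS2} states that $\int_{B_1\cap\{\mathbf d\le1\}}\mathbf d^{\,q}\le CE^q$ for some $q>1$. It leads to Almgren's approximation theorem: for some $\gamma>0$, and for small $E$,
\begin{equation}\label{approx}
\begin{gathered}
\text{there is }f:B_1\to\mathcal A_Q(\R^n)\text{ with }\operatorname{Lip}f\le CE^\gamma\text{ whose graph}\\
\text{agrees with }T\text{ over }B_1,\text{ except over a set of measure at most }CE^{1+\gamma}.
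\end{gathered}
\end{equation}
Neither $q$ nor $\gamma$ is explicit there.

Much has since been learned about the size of singular sets. De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV} proved that $\Sing u$ is rectifiable, and they bounded the Minkowski content of the set of $Q$-points in terms of the frequency. We refer to \cite{KW} for fine asymptotics, and to \cite{CS} for the state of the art for currents. These results do not give an integrability exponent. Indeed the size of $\Sing u$ is not controlled by the energy, as the curves $w^2=P(z)$ with $P$ a small polynomial show. Moreover $|Du|$ can be large near points where the sheets come close without all meeting.

\subsection{Main results}
Our first theorem says that no minimizer is worse than \eqref{example}.

\begin{theorem}\label{main}
Let $m,Q\ge2$ and $n,\ell\ge1$, and set $p=2Q/(\ell Q-1)$. There is a constant $C=C(m,n,Q,\ell)$ such that every minimizer $u:B_2\subset\R^m\to\mathcal A_Q(\R^n)$ satisfies
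\[
\big|\{x\in B_1:\ |D^\ell u(x)|>\lambda\}\big|\le C\lambda^{-p}\Dir(u,B_2)^{p/2}\qquad\text{for all }\lambda>0.
\]
\end{theorem}

In particular $|Du|\in L^q_{loc}$ for every $q<2Q/(Q-1)$, and $|D^2u|\in L^q_{loc}$ for some $q>1$. By \eqref{example}, weak $L^p$ cannot be replaced by $L^p$ when $n\geq2$. Our second theorem concerns currents.

\begin{theorem}\label{main2}
For every $q<Q/(Q-1)$ there is a constant $C=C(m,n,Q,q)$ such that every $T$ as in \eqref{current} satisfies
\[
\big|\{x\in B_1:\ \mathbf m(x)>t\}\big|\le C(E/t)^q\qquad\text{for }0<t\le1.
\]
Consequently $\int_{B_1\cap\{\mathbf d\le1\}}\mathbf d^{\,q}\le CE^q$ for $1\le q<Q/(Q-1)$. For $n\ge2$ both estimates fail when $q>Q/(Q-1)$.
\end{theorem}

\begin{corollary}\label{main3}
Statement \eqref{approx} holds for every $0<\gamma<1/(3Q-1)$. For $n\geq2$ it fails for every $\gamma>1/(3Q-1)$.
\end{corollary}

\subsection{Strategy of the proof}
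We follow the scheme that Alper \cite{Alp} used for the junctions of optimal partitions, which builds on \cite{NV,DMSV}. A gap in the values of the Almgren frequency singles out one part of the singular set. Near this part, pinching of the frequency controls the deviation from an $(m-2)$-plane, and the discrete Reifenberg theorem converts that control into a packing estimate. In our problem the relevant gap is the interval $(1/Q,1/(Q-1))$. It isolates the points modelled on \eqref{example}. Every other singular point is subcritical for the exponent $p$, and is handled by compactness or by induction on $Q$.

Endpoint estimates of this kind are known for minimizing harmonic maps \cite{NV}, following the subcritical estimates of \cite{CN}. There the blowups have degree zero, so a packing estimate is all that is needed. Here they have degree $1/Q$, and one must also bound the amplitude $r^{-1/Q}|u|$ at scale $r$. The amplitude grows as $r$ decreases whenever the frequency is below $1/Q$. This does happen, because a branch point of order $Q$ can break up into branch points of lower order.

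Closeness to a homogeneous map only bounds this deficit by the square root of the pinching, which need not be summable over the scales. The main new step is Proposition \ref{lower}, which bounds the deficit \emph{linearly}. It combines a domain variation in the two normal directions with Wirtinger's inequality on a $Q$-fold circle. The latter is also the source of the exponent $1/Q$ in the planar theory \cite{DS1}. We then stop and restart wherever the amplitude becomes large, as is usual in corona decompositions. The term \emph{neck} is taken from \cite{JN}.

\subsection{Future directions}
We do not decide the endpoint cases $q=Q/(Q-1)$ and $\gamma=1/(3Q-1)$ for currents. Our method also does not determine whether minimizers are H\"older continuous with exponent $1/Q$ when $m\ge3$.

\subsection{Plan of the article}
\begin{itemize}
\item Section \ref{prelim} recalls the basic theory, records the frequency gap, and introduces the constants that we have to bound.
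\item Section \ref{freq} contains the frequency estimates near the model \eqref{example}.
\item Section \ref{necks} proves the packing and amplitude estimates.
\item Section \ref{conclusion} completes the proof of Theorem \ref{main}.
\item Section \ref{currents} deduces Theorem \ref{main2} and Corollary \ref{main3}.
\end{itemize}

\section{Preliminaries}\label{prelim}

We may assume that $m\ge3$, since a planar minimizer remains a minimizer when a dummy variable is added. We fix $\ell$ and set
\[
\alpha=1/Q,\qquad k=m-2,\qquad L=100,\qquad\text{so that}\quad p(\ell-\alpha)=2.
\]
Unless stated otherwise, $C$ and $c$ are positive constants depending only on $m,n,Q,\ell$. We write $\partial_vu$ for the derivative of the sheets along a vector, or vector field, $v$.

\subsection{Variational formulas and compactness}
The following facts are proved in \cite[Chapter 3]{DS1}.

Minimizers are locally H\"older continuous with an exponent $\beta(m,Q)>0$, and the H\"older seminorm is bounded in terms of the energy. They satisfy the Caccioppoli inequality $\Dir(u,B_r)\le Cr^{-2}\int_{B_{2r}}|u|^2$. A locally bounded sequence of minimizers has a subsequence which converges locally uniformly to a minimizer, and the energy converges on compactly contained balls. For every compactly supported Lipschitz vector field $X$,
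\begin{equation}\label{inner}
\int |Du|^2\operatorname{div}X=2\int\sum_i\langle Du_i,Du_i\,DX\rangle .
\end{equation}

The average $Q^{-1}\sum_iu_i$ is harmonic, and subtracting it from each sheet gives another minimizer. \emph{Until Section \ref{currents}, the maps to be estimated have zero average.} This loses no generality in Theorem \ref{main}.

A minimizer which is not identically zero does not vanish on any open set. For such a map we set
\[
H(y,r)=\int_{\partial B_r(y)}|u|^2,\qquad h(y,r)^2=r^{1-m}H(y,r),\qquad I(y,r)=\frac{r\Dir(u,B_r(y))}{H(y,r)} .
\]
At every center $y$, whether or not $u(y)$ is zero,
\begin{equation}\label{mono}
\frac{\partial\log h}{\partial\log r}=I,\qquad
\frac{rH}{2}\,\frac{\partial I}{\partial r}=\int_{\partial B_r(y)}|\partial_{x-y}u-Iu|^2=\int_{\partial B_r(y)}|\partial_{x-y}u|^2-I^2H .
\end{equation}
If $y$ is a \emph{zero}, that is $u(y)=Q\db0$, then the maps $u(y+r\,\cdot)/h(y,r)$ subconverge as $r\downarrow0$. Their limits, the \emph{tangent maps}, are homogeneous minimizers of degree $I(y,0^+)\ge\beta$.

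We denote by $\cB=\cB(u)$ the closed set where $u$ takes fewer than $Q$ distinct values. In a ball which misses $\cB$, or merely $\Sing u$, the map $u$ is a sum of $Q$ harmonic functions.

\subsection{Homogeneous blowups and the gap condition}
By \cite[Proposition 5.1]{DS1}, a nonzero homogeneous planar minimizer has degree $a/b$ with integers $a\geq1$ and $1\le b\le Q$. If the degree is $\alpha$, the map equals $\sum_{w^Q=z}\db{\Lambda w}$ for an injective real linear map $\Lambda$. Any other degree is at least $\alpha'=1/(Q-1)$.

Let $\cC$ be the compact set of $\alpha$-homogeneous minimizers $\varphi$ on $\R^m$ which have $h(0,1)=1$ and are invariant along a $k$-dimensional subspace $V_\varphi$. By the classification, $\cB(\varphi)=V_\varphi$, and one turn around $V_\varphi$ permutes the sheets of $\varphi$ in a single $Q$-cycle. We call a zero \emph{extremal} if one of its tangent maps belongs to $\cC$.

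The zeros form a set of Hausdorff dimension at most $m-2$. Those at which no tangent map is invariant along a $k$-dimensional subspace form a set of dimension at most $m-3$. This is Almgren's stratification; see \cite{Alm,FMS}.

We attach to a ball the weight
\[
\mu(u;y,r)=r^{m-\ell p}\big(r^{2-m}\Dir(u,B_{Lr}(y))\big)^{p/2}.
\]

\begin{lemma}\label{gap}
Let $v\not\equiv Q\db0$ be a minimizer in $B_L$, and let $\theta>0$. The non-extremal zeros of $v$ in $\overline B_1$ can be covered by countably many balls $B_{r_i}(x_i)$ with $x_i\in\overline B_1$, $r_i\le\frac12$ and $\sum_i\mu(v;x_i,r_i)<\theta$.
\end{lemma}

\begin{proof}
Let $x\in\overline B_1$ and $I(x,0^+)\ge a$. By \eqref{mono} and the Caccioppoli inequality,
\begin{equation}\label{weightdecay}
\mu(v;x,r)\le C_v\,r^{m-p(\ell-a)}\qquad\text{for }r\le 1/(2L).
\end{equation}
If a non-extremal zero has a tangent map invariant along a $k$-dimensional subspace, we may take $a=\alpha'$. The exponent in \eqref{weightdecay} then exceeds $m-2$, so these zeros have a cover of arbitrarily small weight.

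The remaining non-extremal zeros have dimension at most $m-3$. It suffices to find a lower bound $a$ for their frequency with $p(\ell-a)<3$. Unless $Q=2$ and $\ell=1$, we have $p\ell\le3$, and $a=\beta$ will do.

If $Q=2$ and $\ell=1$, then $p=4$, and we claim that $a=\frac12$ is allowed. Let $\varphi$ be a nonzero two-valued minimizer on $\R^d$, homogeneous of positive degree. We show by induction on $d$ that the degree is at least $\frac12$. This is known for $d=2$. Let $d\ge3$. If $\varphi$ has a zero $y\neq0$, then its degree is $\lim_{r\to\infty}I(y,r)\ge I(y,0^+)$. A tangent map at $y$ is independent of one variable, so the induction hypothesis applies. Otherwise $\varphi=\db g+\db{-g}$ on the simply connected set $\R^d\setminus\{0\}$. Then $g$ is a harmonic polynomial, and the degree is at least one.
\end{proof}

\subsection{Truncated estimates}
For $K\ge1$ let
\[
N_K(u;y,r)=\sup_{\lambda>0}\lambda^p\big|\{x\in B_r(y):\ \dist(x,\Sing u)\ge r/K,\ |D^\ell u(x)|>\lambda\}\big| .
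\]
If $B_r(y)$ is covered by balls of radius at most $r$, then $N_K(u;y,r)$ is at most the sum of the corresponding quantities for those balls.

Let $M(K)$ be the least constant such that
\begin{equation}\label{best}
N_K(u;y,r)\le M(K)\,\mu(u;y,r)
\end{equation}
for all minimizers in $B_{Lr}(y)$. This inequality is invariant under dilations of the domain and of the target. Interior estimates for harmonic functions show that $M(K)<\infty$. Theorem \ref{main} follows, by letting $K\to\infty$ and covering, once we prove that $\sup_KM(K)<\infty$.

\begin{definition}\label{classes}
Let $0<\delta\le1/L$ and $\eta>0$.
\begin{enumerate}[(i)]
\item The pair $(y,r)$ is \emph{$\delta$-low} if $u$ is a minimizer in $B_{3r/\delta}(y)$ and $I(x,r/\delta)<\alpha+\delta$ for all $x\in\overline B_{r/\delta}(y)$.
\item For $y\in\cB$, the pair $(y,r)$ is \emph{$\eta$-flat} if there is $\varphi\in\cC$ with
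\[
\mathcal G\big(u(y+rx)/h(y,r),\varphi(x)\big)\le\eta\qquad\text{for all }x\in B_L .
\]
\end{enumerate}
\end{definition}

By the monotonicity of $I$,
\begin{equation}\label{hereditary}
(0,1)\text{ is $\delta$-low},\ |y|\le3,\ r\le\tfrac12\quad\Longrightarrow\quad(y,r)\text{ is $\delta$-low}.
\end{equation}
Let $M_\delta(K)$ be the best constant in \eqref{best} for $\delta$-low pairs. Let $M^*_\delta(K)$ be the best constant for $\delta$-low pairs $(y,r)$ with $y\in\cB$ which are \emph{not} $\epsilon$-flat. The number $\epsilon$ is fixed in Proposition \ref{neck}.

\section{Main frequency estimates}\label{freq}

In this section $0\in\cB$, the pair $(0,1)$ is $\eta$-flat with model $\varphi$, and $h(0,1)=1$. The number $\eta$ is small, and $\omega$ denotes any quantity which tends to zero with $\eta$.

\subsection{Flat balls}

\begin{lemma}\label{flat}
The following hold.
\begin{enumerate}[(i)]
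\item The set $\cB\cap B_{50}$ lies within distance $\omega$ of $V_\varphi$.
\item Let $V$ be a $k$-dimensional subspace within a fixed small angle of $V_\varphi$, and let $t\in V\cap B_{10}$. The unit circle of $t+V^\perp$ centered at $t$ misses $\cB$, and the sheets of $u$ form a single $Q$-cycle along it. The disc which it bounds meets $\cB$.
\item If $y\in\cB\cap B_{20}$ and $\frac12\le s\le30$, then $|I(y,s)-\alpha|\le\omega$ and $c\le h(y,s)\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheets of $\varphi$ are separated on compact subsets of $\R^m\setminus V_\varphi$, uniformly over $\cC$. This gives (i) and the first two assertions of (ii). If the disc missed $\cB$, the monodromy would be trivial. Statement (iii) follows from (i) and compactness.
\end{proof}

\subsection{Frequency pinching}
We define the pinching
\[
W(y,r)=I(y,30r)-I(y,r/2),\qquad W(y)=W(y,1).
\]
The next result is the counterpart of the frequency oscillation and distortion bounds of \cite{DMSV,Alp}. The presence of a ball where $u$ is regular allows a short proof.

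\begin{proposition}\label{distortion}
There is a $k$-dimensional subspace $V_0$ such that
\begin{equation}\label{dist}
\dist(y-y',V_0)^2\le C\big(W(y)+W(y')\big)\qquad\text{for all }y,y'\in\cB\cap B_{20}.
\end{equation}
If in addition $|y|,|y'|\ge2$, then
\begin{equation}\label{deriv}
\int_{B_1}|\partial_{y-y'}u|^2\le C\big(W(y)+W(y')\big).
\end{equation}
\end{proposition}

\begin{proof}
Consider the operator $\mathcal L_y=\partial_{x-y}-I(y,1)$. For $\frac12\le s\le30$ we have $|I(y,s)-I(y,1)|\le W(y)\le1$. Hence \eqref{mono} and Lemma \ref{flat}(iii) give
\begin{equation}\label{weiss}
\int_{B_{30}(y)\setminus B_{1/2}(y)}|\mathcal L_yu|^2\le CW(y).
\end{equation}
Fix $a\in V_\varphi^\perp$ with $|a|=3$. The ball $B_1(a)$ misses $\cB$ and lies in all these annuli. In it the sheets $u_i$ are harmonic, and so are the functions $\mathcal L_yu_i$. Since
\[
\mathcal L_y\mathcal L_{y'}-\mathcal L_{y'}\mathcal L_y=\partial_{y'-y},
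\]
interior gradient estimates and \eqref{weiss} yield
\begin{equation}\label{commutator}
\mathfrak q(y-y')\le C\big(W(y)+W(y')\big),\qquad\text{where}\quad\mathfrak q(v)=\int_{B_{1/2}(a)}|\partial_vu|^2 .
\end{equation}
The quadratic form $\mathfrak q$ is close to the corresponding form of $\varphi$, which is at least $c|v|^2$ on $V_\varphi^\perp$. So the two largest eigenvalues of $\mathfrak q$ are at least $c$. Let $V_0$ be spanned by the other $k$ eigenvectors. Then $\dist(v,V_0)^2\le C\mathfrak q(v)$, which proves \eqref{dist}.

Next we use the identity
\[
\mathcal L_yu-\mathcal L_{y'}u=\partial_{y'-y}u+\big(I(y',1)-I(y,1)\big)u .
\]
On $B_{1/2}(a)$, where $\int|u|^2\ge c$, it gives $|I(y,1)-I(y',1)|^2\le C(W(y)+W(y'))$. If $|y|,|y'|\ge2$, then $B_1$ lies in both annuli, and the same identity on $B_1$ gives \eqref{deriv}.
\end{proof}

\subsection{A lower bound for the frequency}
Let $V$ be as in Lemma \ref{flat}(ii). We write $x=t+z$ with $t\in V$ and $z\in V^\perp$. For $t\in V\cap B_1$ we set
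\[
b(t)=\max\{|z|:\ |z|\le1,\ t+z\in\cB\}.
\]
We denote by $D_Vu$ the differential of $u$ along $V$.

\begin{proposition}\label{lower}
With this notation,
\[
\big(\alpha-I(0,1)\big)_+\le C\Big(W(0)+\int_{B_1}|D_Vu|^2+\int_{V\cap B_1}b(t)^2\,dt\Big).
\]
\end{proposition}

\begin{proof}
Let $A=B_1\setminus B_{1/2}$ and $\zeta=\frac12\min\{\frac34,(1-|x|^2)_+\}$, so that $\nabla\zeta=-x\mathbf 1_A$. Let $\partial_\vartheta$ be the angular derivative in $V^\perp$. We test \eqref{inner} with $X=\zeta z$. Using $|z|^2|D_{V^\perp}u|^2=|\partial_zu|^2+|\partial_\vartheta u|^2$, we get
\[
\int_A\Big(|\partial_zu|^2+|\partial_\vartheta u|^2+|z|^2|D_Vu|^2-2\langle\partial_zu,\partial_xu\rangle\Big)=2\int\zeta\,|D_Vu|^2 .
\]
Since $\partial_x=\partial_t+\partial_z$, we have $|\partial_zu|^2-2\langle\partial_zu,\partial_xu\rangle=|\partial_tu|^2-|\partial_xu|^2$. Therefore
\[
\int_A|\partial_\vartheta u|^2\le\int_A|\partial_xu|^2+\int_{B_1}|D_Vu|^2 .
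\]
By the last identity in \eqref{mono} and the monotonicity of $I$,
\begin{equation}\label{upperangular}
\int_A|\partial_\vartheta u|^2\le I(0,1)^2\int_A|u|^2+CW(0)+\int_{B_1}|D_Vu|^2 .
\end{equation}

Now consider a circle $\{t\}\times\{|z|=s\}$ with $b(t)<s\le1$. It is homotopic to the circle of radius one within the complement of $\cB$. By Lemma \ref{flat}(ii), $u=\sum_{j=1}^Q\db{g(\vartheta+2\pi j)}$ on it, for a smooth $2\pi Q$-periodic function $g$. This function has mean zero, because $u$ has zero average. Wirtinger's inequality gives $\int|\partial_\vartheta u|^2\ge\alpha^2\int|u|^2$ on the circle.

The other circles in $A$ fill a set of measure at most $\pi\int b^2$, and $|u|\le C$ there. Hence
\begin{equation}\label{lowerangular}
\int_A|\partial_\vartheta u|^2\ge\alpha^2\int_A|u|^2-C\int_{V\cap B_1}b^2 .
\end{equation}
The claim follows from \eqref{upperangular}, \eqref{lowerangular} and $\int_A|u|^2\ge c$.
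\end{proof}

\section{Size estimate in necks}\label{necks}

This section is devoted to the following proposition.

\begin{proposition}\label{neck}
There are $\epsilon>0$ and $C_0$, depending only on $m,n,Q,\ell$, such that for all $0<\delta\le1/L$ and $K\geq1$,
\[
M_\delta(K)\le C_0\big(1+M^*_\delta(K)\big)+\tfrac12M_\delta(K).
\]
\end{proposition}

Let $(0,1)$ be $\delta$-low, with $\Dir(u,B_L)=1$. We fix $\lambda$ and estimate the measure of
\[
S=\{x\in B_1:\ \dist(x,\Sing u)\ge1/K,\ |D^\ell u(x)|>\lambda\}.
\]
We may assume that $\lambda$ is larger than any given constant. We set
\[
s_0=\lambda^{-1/(\ell-\alpha)},\qquad \tau=\frac1{400m},\qquad r_1=\frac{\tau}{100},
\]
so that $s_0^2=\lambda^{-p}$. A large constant $A_0$ will be chosen in Lemma \ref{amplitude}, and $\epsilon$ will be chosen after it. From now on $\omega$ denotes any quantity which tends to zero with $\epsilon$. The constants $C$ and $c$ do not depend on $\epsilon$, $\delta$, $K$ or $\lambda$.

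\subsection{Stopping radii}
Let $\cB_0=\cB\cap\overline B_3$. For $y\in\cB_0$, let $s(y)$ be the largest $s\in\{\frac12,\frac14,\frac18,\dots\}$ for which one of the following holds:
\begin{enumerate}
\item[(a)] $s\le s_0$;
\item[(b)] $s>s_0$, and $(y,s)$ is not $\epsilon$-flat;
\item[(c)] $s>s_0$, the pair $(y,s)$ is $\epsilon$-flat, and $h(y,s)>A_0s^\alpha$.
\end{enumerate}
We say that $y$ is of type (a), (b) or (c) accordingly. At each dyadic scale $\sigma\in(s(y),\frac12]$ the pair $(y,\sigma)$ is $\epsilon$-flat, and
\begin{equation}\label{size}
|u|\le CA_0\sigma^\alpha\quad\text{in }B_{L\sigma}(y).
\end{equation}

We regularize $s$ by the $\tau$-Lipschitz function
\[
\rho(x)=\inf_{y\in\cB_0}\big(s(y)/10+\tau|x-y|\big).
\]
On $\cB_0$ it satisfies $s_0/20\le\rho\le s/10$. We claim that
\begin{equation}\label{allflat}
(x,r)\text{ is $\omega$-flat whenever }x\in\cB_0\text{ and }\rho(x)/10\le r\le r_1 .
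\end{equation}
Indeed, there is $y\in\cB_0$ with $s(y)\le200r$ and $|x-y|\le20r/\tau$. The dyadic scale $\sigma\in(20r/\tau,40r/\tau]$ lies in $(s(y),\frac12]$, so $(y,\sigma)$ is $\epsilon$-flat. By Lemma \ref{flat}(i), $x$ lies within $\omega\sigma$ of the axis of the model. The model is invariant under translations along its axis, and $\sigma/r$ is bounded above and below. This gives \eqref{allflat}.

By \eqref{allflat}, Lemma \ref{flat}(iii) and telescoping, if $x\in\cB_0$ and $\rho(x)/10\le r_1$, then
\begin{equation}\label{telescope}
\int_{\rho(x)/10}^{r_1}W(x,r)\frac{dr}r\le(\log60)\big(I(x,30r_1)-I(x,\rho(x)/20)\big)\le\omega .
\end{equation}

Choose a maximal family of points $x_i\in\cB_0$ for which the balls $B_{\rho_i/10}(x_i)$ are disjoint, where $\rho_i=\rho(x_i)$. The family is finite. For each $x\in\cB_0$ there is an index $i$ with $\rho(x)/2\le\rho_i\le2\rho(x)$ and $|x-x_i|\le\frac12\min\{\rho(x),\rho_i\}$. We define
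\[
\nu=\sum_i\rho_i^k\,\delta_{x_i},\qquad \nu_t=\sum_{\rho_i\le t}\rho_i^k\,\delta_{x_i}.
\]

\subsection{Packing bounds}
For a measure $\sigma$ let
\[
\beta^2_\sigma(x,s)=\inf_P s^{-k-2}\int_{B_s(x)}\dist(y,P)^2\,d\sigma(y),
\]
where $P$ ranges over the affine $k$-planes. We use the discrete Reifenberg theorem.

\begin{theorem}[Naber--Valtorta \cite{NV}]\label{reifenberg}
There are $\delta_R,C_R>0$, depending only on $m$, with the following property. Let $B_{s_i}(z_i)\subset B_{2t}(z)$ be disjoint balls with $z_i\in B_t(z)$, and let $\sigma=\sum_is_i^k\delta_{z_i}$. Suppose that
\[
\int_{B_l(y)}\int_0^l\beta^2_\sigma(x,s)\,\frac{ds}s\,d\sigma(x)\le\delta_R\,l^k\qquad\text{whenever }B_l(y)\subset B_{2t}(z).
\]
Then $\sum_is_i^k\le C_Rt^k$.
\end{theorem}

\begin{lemma}\label{packing}
If $\epsilon$ is small, then $\nu(\R^m)\le C$ and
\begin{align}
\nu_r(B_r(z))&\le Cr^k&&\text{for all }z\in\R^m,\ r>0,\label{upper}\\
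\nu(B_r(x))&\ge cr^k&&\text{for all }x\in\cB\cap\overline B_{5/2},\ 2\rho(x)\le r\le1.\label{lowerAR}
\end{align}
\end{lemma}

\begin{proof}
\emph{Upper bound.} We prove by upward induction on the dyadic scale $t\le r_1/2$ that $\nu_t(B_t(z))\le10^kC_Rt^k$ for all $z$. This is trivial for $t<s_0/20$. Assume it for all dyadic scales below $t$.

Let $s\le2t$. Cover $B_{2s}(y)$ by a bounded number of balls of dyadic radius $t'\in(s/8,s/4]$. By disjointness, $B_{2s}(y)$ contains a bounded number of atoms with $t'<\rho_i\le10s$. Hence we have the coarse bound
\begin{equation}\label{coarse}
\nu_{10s}(B_{2s}(y))\le Cs^k\qquad\text{for all }y\in\R^m,\ s\le2t .
\end{equation}

Let $x$ be an atom. If $B_s(x)$ contains no other atom, then $\beta_\nu(x,s)=0$. Otherwise, by disjointness, every atom in $B_s(x)$ has $\rho_i\le10s$, including $x$. In that case \eqref{allflat} and \eqref{dist} give
\[
\beta^2_\nu(x,s)\le Cs^{-k}\int_{B_s(x)}\big(W(x,s)+W(y,s)\big)\,d\nu_{10s}(y).
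\]
For $l\le2t$, Fubini's theorem, \eqref{coarse} and \eqref{telescope} now yield
\[
\int_{B_l(y)}\int_0^l\beta_\nu^2\,\frac{ds}s\,d\nu\le C\int_0^l\int_{B_{2l}(y)}W(x,s)\,d\nu_{10s}(x)\frac{ds}s\le\omega\,\nu_{10l}(B_{2l}(y))\le\omega l^k .
\]
For small $\epsilon$, Theorem \ref{reifenberg} applies to the balls $B_{\rho_i/10}(x_i)$ with $\rho_i\le t$ and $x_i\in B_t(z)$. This closes the induction. Covering and disjointness then give \eqref{upper} for all $r$, and the bound on the total mass.

\emph{Lower bound.} Let $r'=\min\{r,r_1\}$. If $\rho(x)\ge\tau r'$, a single atom gives \eqref{lowerAR}. Otherwise $(x,r')$ is $\omega$-flat. By Lemma \ref{flat}(i) and (ii), the projection of $\cB\cap B_{r'/2}(x)$ onto the axis contains a $k$-disc of radius $r'/4$. On this set $\rho\le2\tau r'$, so it is covered by balls $B_{\rho_i}(x_i)$ with centers in $B_{r'}(x)$. Projecting these balls gives $\nu(B_{r'}(x))\ge c(r')^k$.
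\end{proof}

\subsection{Amplitude bound}
For $x\in\cB_0$ with $\rho(x)<r_1$ we set
\[
J(x)=\int_{\rho(x)}^{r_1}\big(\alpha-I(x,r)\big)_+\frac{dr}r ,
\]
and we set $J(x)=0$ if $\rho(x)\geq r_1$.

\begin{lemma}\label{carleson}
We have $\int_{\overline B_{9/4}}J\,d\nu\le\omega$.
\end{lemma}

\begin{proof}
Let $x\in\cB\cap\overline B_{9/4}$ and $\rho(x)/\tau\le r\le r_1$. Then $\rho\le21\tau r$ on $B_{20r}(x)$. We claim that
\begin{equation}\label{deficit}
\big(\alpha-I(x,r)\big)_+\le CW(x,r)+Cr^{-k}\int_{B_{20r}(x)}\Big(W(y,r)+\omega\frac{\rho(y)}r\Big)\,d\nu(y).
\end{equation}
Rescale so that $x=0$, $r=1$ and $h(0,1)=1$. Let $\varphi$ be the model given by \eqref{allflat}, and put $\Sigma=\int_{B_{20}}W\,d\nu$.

\emph{Step 1: choice of the plane.} Let $e_1,\dots,e_k$ be an orthonormal basis of $V_\varphi$. Put $a_0=5e_1$, $a_j=5e_1+e_j$ and $\kappa=1/(10m)$. By Lemma \ref{flat}, there is a point of $\cB$ within $\omega$ of each $a_j$. At that point $2\rho\le16\tau\le\kappa/2$, so \eqref{lowerAR} gives $\nu(B_\kappa(a_j))\ge c$. We can therefore choose atoms $y_j\in B_\kappa(a_j)$ with $W(y_j)\le C\Sigma$, for $0\le j\le k$.

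The vectors $y_j-y_0$ are uniformly independent. Their span $V$ is within angle $\omega$ of $V_\varphi$. By \eqref{deriv},
\[
\int_{B_1}|D_Vu|^2\le C\Sigma .
\]
By \eqref{dist}, $V$ is within angle $C\Sigma^{1/2}$ of $V_0$. Using \eqref{dist} again,
\begin{equation}\label{distV}
\dist(y,V)^2\le C\big(W(0)+W(y)+\Sigma\big)\qquad\text{for }y\in\cB\cap B_{20}.
\end{equation}

\emph{Step 2: the width of $\cB$.} Let $t\in V\cap B_1$. A point of $\cB$ realizing $b(t)$ lies in one of the balls $B_{\rho_i}(x_i)$, with $x_i\in B_3$. Then $t$ lies in the projection of this ball onto $V$, and $b(t)\le\dist(x_i,V)+\rho_i$. Also $b(t)\le\omega$, by Lemma \ref{flat}(i). Hence $b(t)^2\le2\dist(x_i,V)^2+\omega\rho_i$, and
\[
\int_{V\cap B_1}b^2\le C\int_{B_3}\big(\dist(y,V)^2+\omega\rho(y)\big)\,d\nu(y)\le C\Big(W(0)+\Sigma+\omega\int_{B_{20}}\rho\,d\nu\Big).
\]
The last step uses \eqref{distV} and \eqref{upper}. Proposition \ref{lower} now gives \eqref{deficit}.

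\emph{Step 3: summation.} The scales $\rho(x)\le r\le\min\{\rho(x)/\tau,r_1\}$ contribute at most $\omega$ to $J(x)$, by Lemma \ref{flat}(iii). For the other scales we integrate \eqref{deficit} against $d\nu(x)\,dr/r$. By Fubini's theorem and \eqref{upper},
\[
\int_{\overline B_{9/4}}J\,d\nu\le\omega\,\nu(\R^m)+C\int_{\{\rho<r_1\}}\int_{\rho(y)}^{r_1}\Big(W(y,r)+\omega\frac{\rho(y)}r\Big)\frac{dr}r\,d\nu(y).
\]
The inner integral is at most $\omega$ by \eqref{telescope}, and $\nu(\R^m)\le C$.
\end{proof}

By Vitali's lemma, there are finitely many $y_j\in\cB\cap\overline B_2$, with $s_j=s(y_j)$, such that the balls $B_{s_j/5}(y_j)$ are disjoint and
\begin{equation}\label{vitali}
\bigcup_{y\in\cB\cap\overline B_2}B_{s(y)/5}(y)\subset\bigcup_jB_{s_j}(y_j).
\end{equation}

\begin{lemma}\label{amplitude}
There is $A_0=A_0(m,n,Q)$ such that, for small $\epsilon$,
\[
\sum_js_j^k\le C,\qquad\sum_{y_j\text{ of type (c)}}s_j^k\le\omega .
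\]
\end{lemma}

\begin{proof}
Since $2\rho(y_j)\le s_j/5$, the lower bound \eqref{lowerAR} gives $s_j^k\le C\nu(B_{s_j/5}(y_j))$. This proves the first estimate.

A flat pair $(y,s)$ has $I(y,s)\ge\alpha/2$. As the energy is at most one,
\begin{equation}\label{top}
h(y,s)^2\le Cs^{2-m}.
\end{equation}
So if $A_0$ is large, every $y_j$ of type (c) has $s_j<r_1$. Let $x\in B_{s_j/5}(y_j)$ be an atom. Then $|x|\le9/4$ and $\rho(x)\le s_j$. By Lemma \ref{flat}(iii), \eqref{mono}, and \eqref{top} for the flat pair $(x,r_1)$,
\[
cA_0s_j^\alpha\le h(x,s_j)=h(x,r_1)\exp\Big(-\int_{s_j}^{r_1}I(x,r)\frac{dr}r\Big)\le Cs_j^\alpha e^{J(x)} .
\]
The constants here do not depend on $A_0$. We fix $A_0$ so large that this forces $J(x)\ge1$. The second estimate then follows from Lemma \ref{carleson} and Chebyshev's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{neck}}
We estimate $\lambda^p|S|$ in three parts.

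\emph{Points outside the balls $B_{s_j}(y_j)$.} Let $x\in S$ be such a point, and let $d=\dist(x,\cB)$. The sheets are harmonic in $B_d(x)$. If $d\ge r_1$, then $|D^\ell u(x)|\le C$, which is impossible since $\lambda$ is large. So $d<r_1$.

Let $y\in\cB$ be a nearest point to $x$. By \eqref{vitali}, $s(y)\le5d$. Applying \eqref{size} at the dyadic scale $\sigma\in(5d,10d]$, we get
\[
\lambda<|D^\ell u(x)|\le Cd^{\alpha-\ell}.
\]
Thus $d\le Cs_0$ and $\rho(y)\le Cs_0$. By \eqref{lowerAR} and $\nu(\R^m)\le C$, the points $y$ arising in this way can be covered by $Cs_0^{-k}$ balls of radius $Cs_0$. Hence these points $x$ form a set of measure at most $Cs_0^2=C\lambda^{-p}$.

\emph{Balls of type (a).} Their total measure is at most $Cs_0^2\sum_js_j^k\le C\lambda^{-p}$.

\emph{Balls of types (b) and (c).} If $s_j<\frac12$, then \eqref{size} at scale $2s_j$ and the Caccioppoli inequality give $s_j^{2-m}\Dir(u,B_{Ls_j}(y_j))\le Cs_j^{2\alpha}$. For $s_j=\frac12$ the same bound is trivial. Therefore
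\[
\mu(u;y_j,s_j)\le Cs_j^{m-p(\ell-\alpha)}=Cs_j^k .
\]
All pairs $(y_j,s_j)$ are $\delta$-low by \eqref{hereditary}, and those of type (b) are not $\epsilon$-flat. By Lemma \ref{amplitude}, these balls contribute at most $CM^*_\delta(K)+\omega M_\delta(K)$ to $\lambda^p|S|$.

We fix $\epsilon$ so small that $\omega\le\frac12$ in the last bound, and take the supremum over $\lambda$ and $u$. \qed

\section{Proof of the main estimate}\label{conclusion}

We argue by induction on $Q$. Suppose that a minimizer \emph{splits} in $B_{2r}(x)$ as a sum of two minimizers with fewer than $Q$ values. Each summand is harmonic, or satisfies Theorem \ref{main} with an exponent larger than $p$. Hence $N_K(u;x,r)$ is bounded in terms of $r$ and $\Dir(u,B_{2r}(x))$, independently of $K$.

\subsection{A covering by compactness}

\begin{lemma}\label{soft}
Let $u^j$ be minimizers with $\Dir(u^j,B_L)=1$, and suppose that $N_{K_j}(u^j;0,1)\to\infty$. Then a subsequence converges locally uniformly in $B_L$ to a minimizer $v$. Given $\theta>0$ and $0<\delta\le1/L$, there are a constant $C_v$ and finite families $\mathcal F,\mathcal F'$ of pairs $(x,r)\in\overline B_1\times(0,\frac12]$ such that, for large $j$,
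\[
N_{K_j}(u^j;0,1)\le C_v+\sum_{\mathcal F\cup\mathcal F'}N_{K_j}(u^j;x,r),\qquad\sum_{\mathcal F}\mu(u^j;x,r)\le\theta .
\]
The pairs in $\mathcal F'$ are $\delta$-low for $u^j$. The family $\mathcal F'$ is empty if $v$ has no extremal zero.
\end{lemma}

\begin{proof}
The oscillation of $u^j$ on compact sets is bounded, by the H\"older estimate. Suppose that $|u^j(0)|\to\infty$ along a subsequence. As the average is zero, $u^j(0)$ then consists of two clusters whose distance tends to infinity. So $u^j$ splits in $B_2$, and $N_{K_j}(u^j;0,1)$ stays bounded, contrary to the hypothesis. Thus a subsequence converges.

If $v\equiv Q\db0$, let $\mathcal F$ be a finite cover of $\overline B_1$ by balls of radius $\frac12$, and let $\mathcal F'$ be empty. The weights tend to zero, so the conclusion holds.

Otherwise we cover $\overline B_1$ by three kinds of open balls.
\begin{itemize}
\item The non-extremal zeros of $v$ are covered as in Lemma \ref{gap}.
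\item A point $x$ which is not a zero has a ball $B_{2r}(x)$ in which $u^j$ splits for all large $j$. We use $B_r(x)$.
\item Let $x$ be an extremal zero. Every $\varphi\in\cC$ has $I(y,s)\le\lim_{s'\to\infty}I(y,s')=\alpha$ for all $y$ and $s$. So for a suitable small $r$ the pair $(x,r)$ is $\delta$-low for $v$, and hence for $u^j$ when $j$ is large.
\end{itemize}
We extract a finite subcover. The balls of the first kind form $\mathcal F$, those of the second kind account for $C_v$, and those of the third kind form $\mathcal F'$. The bound on the weights follows from the convergence of the energies.
\end{proof}

\subsection{Entering and leaving a neck}

\begin{lemma}\label{enter}
For each $0<\delta\le1/L$ there is $C_\delta$ such that $M(K)\le C_\delta(1+M_\delta(K))$ for all $K$.
\end{lemma}

\begin{proof}
Otherwise there are $K_j$ with $M(K_j)\ge j(1+M_\delta(K_j))$. Choose $u^j$ with $\Dir(u^j,B_L)=1$ and $N_{K_j}(u^j;0,1)\ge\frac12M(K_j)$. Lemma \ref{soft} with $\theta=\frac14$ gives
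\[
\tfrac12M(K_j)\le C'\big(1+M_\delta(K_j)\big)+\tfrac14M(K_j),
\]
with $C'$ independent of $j$. This is a contradiction for large $j$.
\end{proof}

\begin{lemma}\label{leave}
For each $\theta>0$ there are $0<\delta\le1/L$ and $C_\theta$ such that $M^*_\delta(K)\le C_\theta+\theta M_\delta(K)$ for all $K$.
\end{lemma}

\begin{proof}
Otherwise there are $\delta_j\to0$, numbers $K_j$, and minimizers $u^j$ with the following properties. We have $\Dir(u^j,B_L)=1$ and $0\in\cB(u^j)$, the pair $(0,1)$ is $\delta_j$-low but not $\epsilon$-flat, and
\begin{equation}\label{contra}
N_{K_j}(u^j;0,1)>j+\theta M_{\delta_j}(K_j).
\end{equation}
Let $v$ be the limit given by Lemma \ref{soft}. The frequency of $u^j$ at the origin is at most one up to scale $1/\delta_j$. By \eqref{mono}, we may therefore assume that $u^j\to v$ locally uniformly in all of $\R^m$. Then $\Dir(v,B_L)=1$ and $0\in\cB(v)$, and the frequency of $v$ is at most $\alpha$ at every point and every scale.

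Suppose that $v$ has an extremal zero $x$. Then $I(x,\cdot)\equiv\alpha$, so $v$ is homogeneous about $x$. Hence $v$ is a positive multiple of $\varphi(\cdot-x)$ for some $\varphi\in\cC$. Since $0\in\cB(v)=x+V_\varphi$, the map $v$ is a multiple of $\varphi$ itself. Thus $(0,1)$ is $\epsilon$-flat for $u^j$ when $j$ is large, which we have excluded.

So $v$ has no extremal zero, and $\mathcal F'$ is empty. The pairs in $\mathcal F$ are $\delta_j$-low by \eqref{hereditary}. Lemma \ref{soft} gives $N_{K_j}(u^j;0,1)\le C_v+\theta M_{\delta_j}(K_j)$, which contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta$ be given by Lemma \ref{leave} with $\theta=1/(4C_0)$. Proposition \ref{neck} yields
\[
M_\delta(K)\le C_0(1+C_\theta)+\tfrac34M_\delta(K).
\]
As $M_\delta(K)$ is finite, it is bounded independently of $K$. By Lemma \ref{enter}, so is $M(K)$.
\end{proof}

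\section{Area-minimizing currents}\label{currents}

Let $q_0=Q/(Q-1)$. We pass from minimizers to currents through the following result, and then iterate in the manner of Caffarelli and Peral \cite{CP}.

\begin{theorem}[{De Lellis--Spadaro \cite[Theorems 2.4 and 2.6]{DS2}}]\label{harmonic}
There are $\gamma_1,C>0$, and for each $\theta>0$ an $\epsilon_\theta>0$, with the following property. Let $T$ satisfy \eqref{current} over $B_{40}$ in place of $B_4$, with $\mathbf e(B_{40})\le E|B_{40}|$ and $E\le\epsilon_\theta$. Then there are a closed set $G\subset B_{10}$, a Lipschitz $Q$-valued map $f$ on $B_{10}$ whose graph agrees with $T$ over $G$, and a minimizer $w$ on $B_{10}$, such that
\begin{gather*}
\operatorname{Lip}f\le CE^{\gamma_1},\qquad |B_{10}\setminus G|+\Big|\mathbf e(B_{10})-\frac12\int_{B_{10}}|Df|^2\Big|\le CE^{1+\gamma_1},\\
\int_{B_{10}}\big(|Df|-|Dw|\big)^2\le\theta E .
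\end{gather*}
\end{theorem}

\begin{lemma}\label{onestep}
For each $N\ge1$ there is $\epsilon(N)>0$ such that, if $T$ is as in Theorem \ref{harmonic} with $E\le\epsilon(N)$, then $|\{x\in B_2:\mathbf m(x)>NE\}|\le CN^{-q_0}$. The constant $C$ does not depend on $N$.
\end{lemma}

\begin{proof}
Over $G$ the density of $\mathbf e$ is $\frac12|Df|^2(1+O(E^{2\gamma_1}))$. The estimates of Theorem \ref{harmonic} then give $\mathbf e(B_{10}\setminus G)\le CE^{1+\gamma_1}$. So for small $E$, the measure $\mathbf e-\frac12|Dw|^2dx$ has total variation at most $C\sqrt\theta E$ in $B_{10}$, and $\Dir(w,B_{10})\le CE$.

By Theorem \ref{main} with $\ell=1$, the norm of $|Dw|^2$ in weak $L^{q_0}(B_5)$ is at most $CE$. The Hardy--Littlewood maximal operator is bounded on weak $L^{q_0}$, and it is of weak type $(1,1)$ on measures. Hence the set in question has measure at most $C(N^{-q_0}+\sqrt\theta/N)$. We choose $\theta=N^{-2q_0}$.
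\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $N$ be large, and put $\epsilon_0=\epsilon(2^{-m-1}N)$. For $\Lambda\ge1$, let $F(\Lambda)$ be the supremum of $|\{\mathbf m>t\}\cap B_1|$ over all $t\le\epsilon_0$ and all $T$ satisfying \eqref{current} over $B_{40}$ with $\mathbf e(B_{40})\le(t/\Lambda)|B_{40}|$. We claim that
\begin{equation}\label{iteration}
F(\Lambda)\le CN^{-q_0}F(\Lambda/N)\qquad\text{for }\Lambda\ge N^2,
\end{equation}
with $C$ independent of $N$.

Put $E=t/\Lambda$. For $x\in B_1$ with $\mathbf m(x)>t$, let $r_x$ be the largest $s\le1$ with $\mathbf e(B_s(x))\ge NE|B_s|$. Since $N$ is large, $r_x\le1/400$. On $B_{r_x}(x)$ we have $\mathbf m\ge2^{-m}NE$. By Vitali's lemma and Lemma \ref{onestep}, the set $\{\mathbf m>t\}\cap B_1$ is covered by balls $B_{5r_i}(x_i)$, where $r_i=r_{x_i}$ and $\sum_ir_i^m\le CN^{-q_0}$.

By the maximality of $r_i$, we have $\mathbf e(B_{200r_i}(x_i))\le NE|B_{200r_i}|$. Also, if $x\in B_{5r_i}(x_i)$ and $5r_i<s\le1$, then $\mathbf e(B_s(x))\le2^mNE|B_s|\le t|B_s|$. So only radii up to $5r_i$ matter for the set $\{\mathbf m>t\}\cap B_{5r_i}(x_i)$. After rescaling, its measure is at most $(5r_i)^mF(\Lambda/N)$. Summing over $i$ proves \eqref{iteration}.

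Given $q<q_0$, we fix $N$ so that $CN^{-q_0}\le N^{-q}$. Then $F(\Lambda)\le C\Lambda^{-q}$. Covering $B_1$ by balls of radius $1/40$ gives the first estimate of the theorem for $CE\le t\le\epsilon_0$. It is trivial for $t\le CE$, and the range $\epsilon_0<t\le1$ follows from the case $t=\epsilon_0$. Since $\mathbf d\le\mathbf m$ almost everywhere, the integral estimate follows by using a slightly larger exponent.

For optimality, consider the area-minimizing currents
\[
T_a=\{w^Q=a^Qz\}\times\R^{m-2},\qquad a\downarrow0 .
\]
Their excess is comparable to $a^2$, and $\mathbf d$ is a constant multiple of $a^2|z|^{2\alpha-2}$. Hence
\begin{equation}\label{sharp}
\big|\{\mathbf d>t\}\cap B_1\big|\ge c\min\{1,(E/t)^{q_0}\},
\end{equation}
and $|\{\frac12<\mathbf d\le1\}\cap B_1|\ge cE^{q_0}$. This rules out both estimates when $q>q_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
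By \cite[Proposition 3.2]{DS2}, for $CE<t<1$ the current agrees over $\{\mathbf m\le ct\}\cap B_1$ with the graph of a $Q$-valued map of Lipschitz constant at most $Ct^{1/2}$. Take $t=E^{2\gamma}$. By Theorem \ref{main2}, the exceptional set has measure at most $CE^{(1-2\gamma)q}$ for every $q<q_0$. Now
\[
(1-2\gamma)q_0>1+\gamma\quad\Longleftrightarrow\quad\gamma<\frac1{3Q-1},
\]
which proves the first assertion.

Conversely, if a graph of Lipschitz constant $CE^\gamma$ agrees with $T_a$ over a set, then $\mathbf d\le CE^{2\gamma}$ almost everywhere on that set. By \eqref{sharp}, the complement has measure at least $c\min\{1,E^{(1-2\gamma)q_0}\}$. For $\gamma>1/(3Q-1)$ this is not $O(E^{1+\gamma})$.
\end{proof}

\end{document}
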